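\documentclass[a4paper,11pt,fleqn]{scrreprt}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Oc}{\mathcal O}
\newcommand{\nf}{\mathfrak n}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Norm}{\operatorname{N}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
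\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Huge\textbf{Cohomology of hyperbolic 7-manifolds\\[1ex] of triality type}}

\vspace{1cm}
\textbf{Abstract}
\end{center}

We prove that every arithmetic hyperbolic 7-manifold of triality type has finite covers with arbitrarily large Betti numbers in the degrees $2$, $3$, $4$ and $5$. Along suitable congruence covers these Betti numbers grow at least like the volume to the power $11/28-\varepsilon$. Bergeron and Clozel have shown that the first Betti number of the congruence covers is zero, so the degrees in which these covers can have cohomology are now completely known. The classes are endoscopic. Those of degree two come from Hilbert modular forms of weight six, and those of degree three from cusp forms over a cubic extension with one complex place.

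\tableofcontents

\chapter{Introduction and overview}

\section{Congruence manifolds and cohomology}

Let $F$ be a totally real number field with adeles $\A$ and let $G$ be a simply connected, absolutely almost simple group over $F$. We suppose that $G(F_{v_0})\cong\Spin(n,1)$, $n\geq4$, at one real place $v_0$ and that $G$ is compact at the other real places. For a compact open subgroup $K\subset G(\A_f)$ we set
\begin{equation*}
M_K:=(G(F)\cap K)\backslash\Hy^n .
\end{equation*}
If $K$ is small enough, this is a hyperbolic manifold of finite volume. Up to commensurability these are all the arithmetic hyperbolic manifolds of dimension $n$. A basic problem is to determine the degrees $k$ in which
\begin{equation*}
H^k(G):=\varinjlim_K H^k(M_K,\C)
\end{equation*}
is non-zero.

When $G$ is the spin group of a quadratic form, \cite{Mi} and \cite{MR} produced classes in all degrees from totally geodesic cycles. For odd $n$ there is a second family, defined by skew-hermitian forms over quaternion algebras. Here $H^1(G)\neq0$ was proved in \cite{Li}, \cite{RV} and \cite{LM}. For higher degrees see \cite{Li} and \cite{BC1}.

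\section{Manifolds of triality type}

For $n=7$ there is a third family. The group $\Spin(7,1)$ is of type $D_4$, and the Galois group of $F$ may permute the three outer nodes of the Dynkin diagram transitively. We then say that $G$, and any hyperbolic manifold commensurable with $M_K$, is of \emph{triality type}. The action on the outer nodes defines a cubic extension $E/F$ with exactly one complex place.

These manifolds are closed, and they behave differently from the other two families: Bergeron and Clozel \cite{BC2} proved $H^1(G)=0$, and therefore $H^6(G)=0$. For the degrees $2,3,4,5$ we know of no earlier non-vanishing result, so that all the $M_K$ could have been rational homology spheres. The usual constructions are not available. Geodesic cycles and theta series are built from a classical description of $G$ over $F$. The Lefschetz numbers of \cite{RS} and \cite{BLS} would require an outer automorphism defined over $F$, and $G$ has none.

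\section{Endoscopic cohomology classes}

The highest root of $D_4$ and the three outer simple roots are pairwise orthogonal. The Galois group fixes the first of these and permutes the other three. This gives an elliptic endoscopic group
\begin{equation*}
H=(SL_2\times\Res_{E/F}SL_2)/\mu_2
\end{equation*}
of $G$. On four orthogonal coroots, a Weyl conjugate of the half sum $\rho$ of the positive roots can take the values $(5,1,1,1)$ or $(1,3,3,3)$. The value $1$ is the infinitesimal character of the trivial representation of $SL_2$. So we are led to two kinds of automorphic representations of $PGL_2(\A)\times PGL_2(\A_E)$:
\begin{equation*}
\tau\boxtimes 1\ \text{ with $\tau$ of weight $6$},\qquad 1\boxtimes\tau'\ \text{ with $\tau'$ of weight $4$}.
\end{equation*}
We show that, under local conditions at finitely many places, the first kind lifts to $H^2(G)$ and the second kind to $H^3(G)$ (Theorem \ref{lift}). Counting vectors in the lifts gives our main result.

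\begin{thm}
Let $G$ be of triality type. There are a finite set $S$ of finite places and a compact open subgroup $K_S\subset\prod_{v\in S}G(F_v)$ with the following property. For an ideal $\nf\neq\Oc_F$ prime to $S$, let $M(\nf)$ be the closed hyperbolic $7$-manifold of level $K_S$ at $S$ and of principal level $\nf$ outside $S$. Then
\begin{align*}
b_2(M(\nf))=b_5(M(\nf))&\geq c\cdot\vol(M(\nf))^{11/28},\\
b_3(M(\nf))=b_4(M(\nf))&\geq c_\varepsilon\cdot\vol(M(\nf))^{11/28-\varepsilon}
\end{align*}
for every $\varepsilon>0$, with positive constants $c$, $c_\varepsilon$ independent of $\nf$.
\end{thm}

Some comments are in order.
\begin{enumerate}
\item Together with \cite{BC2}, the theorem shows that for $0<k<7$ one has $H^k(G)\neq0$ if and only if $2\leq k\leq5$.
\item The proof uses only the stabilization of the regular elliptic terms of the trace formula and the ordinary fundamental lemma. It does not depend on the weighted fundamental lemma, on the classification of automorphic representations of classical groups, or on \cite{BC2}.
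\item Both lifts are non-tempered at almost all finite places, and this is how we rule out cancellation in the trace formula. Their parameters are analogous to the short root and long root Arthur parameters of $G_2$, see \cite{GG} for the former. The use of the transfer of congruence subgroups \cite{Fe} to count cohomology classes follows \cite{Ma}.
\item We do not decide whether a manifold of triality type has a non-congruence cover with $b_1>0$, and we do not claim that the exponents are optimal.
\end{enumerate}

\section{Outline of the paper}

In Chapter \ref{ch2} we list the endoscopic groups of $G$ with root system $A_1^4$ (Proposition \ref{data}) and recall the facts on transfer which we need.

In Chapter \ref{ch3} we consider Hecke operators for which all other endoscopic groups, including the quasi-split form of $G$, drop out of the trace formula (Proposition \ref{compare}). A calculation at the real places then expresses their traces on $H^k(G)$ by automorphic forms on $SL_2$ (Proposition \ref{identity}).

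In Chapter \ref{ch4} we construct such Hecke operators with non-zero trace on a given $\tau\boxtimes1$ or $1\boxtimes\tau'$ (Lemmas \ref{testS} and \ref{testqs}). We show that all terms with the same Hecke eigenvalues are non-negative multiples of one number (Proposition \ref{bound}), and deduce the theorem.

\chapter{Endoscopic groups of type $A_1^4$}\label{ch2}

From now on $G$ is of triality type. We describe the endoscopic groups which will carry the cohomology classes, and their automorphic representations.

\section{The root system}

The form $\Spin(7,1)$ is outer over $\R$ and the compact form is inner. Hence $E\otimes F_{v_0}=\R\times\C$, and $E\otimes F_v=\R^3$ at the other real places. The only proper parabolic subgroups of $G$ over $F_{v_0}$ belong to a single outer node. This type is not Galois stable over $F$, so $G$ is anisotropic.

We write $\Phi=\{\pm e_i\pm e_j\}$ for the roots, $W$ for the Weyl group and $\rho=(3,2,1,0)$. We set
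\begin{equation*}
\theta_0=e_1+e_2,\quad\theta_1=e_1-e_2,\quad\theta_2=e_3-e_4,\quad\theta_3=e_3+e_4 .
\end{equation*}
The diagram automorphisms fix $\theta_0$ and permute $\theta_1,\theta_2,\theta_3$. Let $W_H\cong(\Z/2)^4$ be generated by the reflections in the $\theta_i$.

\begin{definition}
A \emph{frame} is a set of four mutually orthogonal pairs $\pm\theta$ of roots. If $T\subset G$ is a maximal torus and $\theta$ a root, we define $\kappa_\theta\in\hat T=\operatorname{Hom}(X_*(T),\C^\times)$ by $\kappa_\theta(y)=(-1)^{\langle\theta,y\rangle}$.
\end{definition}

\begin{remark}\label{roots}
The following facts are immediate in coordinates.
\begin{itemize}
\item There are three frames, and each root lies in exactly one. The element $\kappa_\theta$ depends only on the frame of $\theta$, and the coroots on which it is trivial are those of this frame.
\item The stabilizer of $\{\pm\theta_0\}$ in $W$ is $W_H$.
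\item The stabilizer of the frame $\{\pm\theta_i\}$ in $\Aut(\Phi)=W\rtimes S_3$, taken modulo $W_H$, is the group $S_4$ of permutations of the four pairs. The elements of $W$ give the Klein four-group $V_4$, and $S_4/V_4=S_3$.
\item The lattice $X_*(T)$ is spanned by the $\theta_i^\vee$ and $\frac12\sum_i\theta_i^\vee$.
\end{itemize}
\end{remark}

\section{The endoscopic groups}

For a quartic \'etale $F$-algebra $L$ we set $H_L:=(\Res_{L/F}SL_2)/\mu_2$. Its simply connected cover is $H_{L,sc}=\Res_{L/F}SL_2$ and its adjoint group is $H_{L,ad}=\Res_{L/F}PGL_2$.

\begin{proposition}\label{data}
The endoscopic data of $G$ whose semisimple element is conjugate to $\kappa_{\theta_0}$ have groups $H_L$, where $L$ is a quartic algebra with cubic resolvent $E$. Either $L$ is a field or $L=F\times E$. The second case occurs for exactly one equivalence class of data.
\end{proposition}
\begin{proof}
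The dual group $\hat G$ has trivial center. By Remark \ref{roots}, such a datum is therefore the same as a lift to $S_4$ of the homomorphism $\Gal(\overline F/F)\to S_3$ defining $E$, taken up to conjugation by $V_4$. The last point of the remark identifies the group with $H_L$. The image of the lift contains a $3$-cycle, so it is transitive or fixes a letter. In the second case we may conjugate by $V_4$ so that this letter is $\pm\theta_0$. Its stabilizer in $S_4$ maps isomorphically onto $S_3$, and so the lift is unique.
\end{proof}

We use $L$ as an index for these data and write $H:=H_{F\times E}$. All of them are elliptic. As $G$ is simply connected, there are $L$-embeddings $\xi_L:{}^LH_L\to{}^LG$ by \cite{La1}, and we fix them. The center of $\hat H_L$ is finite, so the Weil group acts in $\xi_L$ through a finite quotient. We write $\xi$ for $\xi_{F\times E}$.

\section{Transfer}

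Let $v$ be a place of $F$. Orbital integrals $O_\gamma$ and stable orbital integrals $SO_\gamma$ are normalized by the square root of the absolute value of the Weyl discriminant $D$. Accordingly $\Delta$ is the transfer factor of \cite{LS} without the term $\Delta_{IV}$, and $|\Delta|$ is constant on related pairs. A function $f^L\in C_c^\infty(H_L(F_v))$ is a \emph{transfer} of $f\in C_c^\infty(G(F_v))$ if
\begin{equation*}
SO_{\gamma'}(f^L)=\sum_\gamma\Delta(\gamma',\gamma)\,O_\gamma(f)
\end{equation*}
for all strongly $G$-regular $\gamma'$. For $L=F\times E$ we write $f^H$.

We fix integral models, and obtain hyperspecial subgroups $K_v\subset G(F_v)$ and $K_v^H\subset H(F_v)$ of volume one for almost all $v$. Let $e_{v,k}$ and $e^H_{v,k}$ be the idempotents of their principal congruence subgroups of level $k\geq1$, and let $q_v$ be the order of the residue field. We use the following results.

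\begin{itemize}
\item[(T1)] Transfers exist (\cite{Sh}, \cite{Wa}, \cite{Ng}). At a real place, a $K$-finite function has a $K$-finite transfer (\cite{CD}).
\item[(T2)] For each $L$ and almost all $v$, a function in the spherical Hecke algebra of $G(F_v)$ transfers to its image under the homomorphism of Hecke algebras dual to $\xi_L$ (\cite{Ng}, \cite{Ha}). If $K_v$ is hyperspecial and $L$ is ramified at $v$, such a function transfers to $0$ (\cite{Ko1}, Proposition 7.5).
\item[(T3)] For almost all $v$ and all $k\geq1$, the function $e_{v,k}$ transfers to $r_{v,k}\,e^H_{v,k}$, where
\begin{equation*}
|r_{v,k}|=q_v^{-k(\dim G-\dim H)/2}\,\frac{|G(\Oc_v/\mathfrak p_v^k)|}{|H(\Oc_v/\mathfrak p_v^k)|}=q_v^{8k}\bigl(1+O(q_v^{-2})\bigr).
\end{equation*}
This is \cite{Fe}, Th\'eor\`eme 3.2.3, with $\dim G=28$ and $\dim H=12$.
\end{itemize}

We fix a finite set $S_0$ of finite places with $|S_0|\geq2$. We choose it so that for $v\notin S_0$ the data $G$, $H$, $\xi$ are unramified, (T2) and (T3) hold for $H$, and $v$ is unramified over a prime $p\geq5$.

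\begin{remark}\label{norms}
Let $\gamma\in G(F_v)$ be regular semisimple with centralizer $T$. By Remark \ref{roots}, the stable classes in $H(F_v)$ related to $\gamma$ correspond bijectively to the pairs $\pm\theta$ of roots of $T$ which are stable under $\Gal(\overline F_v/F_v)$. We denote them by $\gamma_\theta$. If $\theta=w\theta_0$ with $w\in W$, the roots $\theta_i$ take the values $(w\theta_i)(\gamma)$ on $\gamma_\theta$. For $\gamma_1$ stably conjugate to $\gamma$ one has
\begin{equation}\label{kappa}
\Delta(\gamma_\theta,\gamma_1)=\Delta(\gamma_\theta,\gamma)\,\langle\inv(\gamma,\gamma_1),\kappa_\theta\rangle .
\end{equation}
If $\Theta$ is a stably invariant character of $H(F_v)$, the Weyl integration formula gives
\begin{equation}\label{weyl}
\Theta(f^H)=\int O_\gamma(f)\sum_{\pm\theta}\Delta(\gamma_\theta,\gamma)\,|D^H(\gamma_\theta)|^{1/2}\,\Theta(\gamma_\theta)\,d\gamma .
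\end{equation}
The integral runs over the regular semisimple conjugacy classes of $G(F_v)$, and $d\gamma$ is locally a Haar measure on $T(F_v)$.
\end{remark}

\section{Representations of the endoscopic groups}

Two strongly regular elements of $H_L(F_v)$ are stably conjugate if and only if they are conjugate under $PGL_2(L_v)$. For $\varphi\in C_c^\infty(H_L(F_v))$ let $\varphi^\flat$ be the average of its conjugates under a set of representatives for the finite cokernel of $H_L(F_v)\to PGL_2(L_v)$. At a real place we take representatives normalizing the maximal compact subgroup. The function $\varphi^\flat$ has the same stable orbital integrals as $\varphi$, and its orbital integrals are constant on stable classes. For an irreducible representation $\sigma_v$ we have $\tr\sigma_v(\varphi^\flat)=\Theta^\flat_{\sigma_v}(\varphi)$, where $\Theta^\flat_{\sigma_v}$ is the average of the conjugates of the character of $\sigma_v$. It is stably invariant.

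\begin{lemma}\label{tilde}
Let $\sigma$ be a discrete automorphic representation of $H_L(\A)$. There is an automorphic representation $\tilde\sigma$ of $GL_2(\A_L)$, trivial or unitary cuspidal on each field factor of $L$, such that for every $v$
\begin{equation*}
\Theta^\flat_{\sigma_v}=c_v(\sigma)\,\Theta_{\tilde\sigma_v}\ \text{ on }SL_2(L_v),\qquad c_v(\sigma)\geq[L_v^\times:L_v^{\times2}]^{-1}.
\end{equation*}
\end{lemma}
\begin{proof}
The pullbacks to $SL_2(\A_L)$ of the forms in $\sigma$ are square integrable and not all zero. So the restriction of $\sigma$ to $SL_2(\A_L)$ has a discrete automorphic constituent. On each field factor this constituent is trivial or cuspidal. In the second case it occurs in the restriction of a unitary cuspidal representation of $GL_2$ (\cite{LL}, \S6). This defines $\tilde\sigma$.

The restriction of $\tilde\sigma_v$ to $SL_2(L_v)$ is a sum of at most $[L_v^\times:L_v^{\times2}]$ distinct irreducible representations, which $PGL_2(L_v)$ permutes transitively (\cite{LL}, \S2). All constituents of $\sigma_v|_{SL_2(L_v)}$ are among them. So the formula holds with $c_v(\sigma)$ the quotient of the lengths of the two restrictions.
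\end{proof}

\chapter{Traces of Hecke operators on cohomology}\label{ch3}

We want a formula for the trace of a Hecke operator on $H^k(G)$. It will hold for operators which are unstable in a strong sense at two places.

\section{Comparison of trace formulas}

Let $v$ be finite and let $\gamma\in G(F_v)$ be regular elliptic with centralizer $T$. Since $H^1(F_v,G)$ is trivial, the conjugacy classes in the stable class of $\gamma$ are parametrized by $H^1(F_v,T)$. The dual of this group is the finite group of Galois invariants in $\hat T$. For an invariant $\kappa$ we have the $\kappa$-orbital integral
\begin{equation*}
O^\kappa_\gamma(f)=\sum_{\gamma_1}\langle\inv(\gamma,\gamma_1),\kappa\rangle\,O_{\gamma_1}(f).
\end{equation*}

\begin{definition}
A function $f\in C_c^\infty(G(F_v))$ is \emph{special} if it is supported on regular elliptic elements and if $O^\kappa_\gamma(f)=0$ unless $\kappa=\kappa_\theta$ for some root $\theta$.
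\end{definition}

We always choose the transfers of a special function to be supported on strongly $G$-regular elliptic elements. We write $m(\cdot)$ for multiplicities in the discrete spectrum.

\begin{proposition}\label{compare}
Let $f=\otimes f_v\in C_c^\infty(G(\A))$ be $K$-finite and special at two finite places $w_1,w_2$. Let $\Sigma$ be a finite set of finite places containing $w_1,w_2$. Then
\begin{equation*}
\sum_\pi m(\pi)\tr\pi(f)=\sum_L\iota_L\sum_\sigma a(\sigma)\prod_{v\in\Sigma\text{ or }v|\infty}\Theta^\flat_{\sigma_v}(f_v^L)\prod_{\text{other }v}\tr\sigma_v(f_v^L).
\end{equation*}
Here $\iota_L>0$, the inner sums run over irreducible unitary representations of $H_L(\A)$, only finitely many $L$ contribute, and all sums converge absolutely. One has $a(\sigma)=m(\sigma)$ if $\sigma_{v_0}$ has regular infinitesimal character.
\end{proposition}
\begin{proof}
As $G$ is anisotropic and $f_{w_1}$ has regular support, the left-hand side is the strongly regular elliptic part of the trace formula. By \cite{La2}, see also \cite{KS}, \S6.4, it is a finite sum over the elliptic endoscopic data $H'$ of positive multiples of
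\begin{equation*}
ST(f^{H'})=\sum_{\gamma'}SO_{\gamma'}(f^{H'}),
\end{equation*}
where $\gamma'$ runs through the strongly $G$-regular elliptic stable classes in $H'(F)$. The factor at $w_1$ of a summand is a multiple of a $\kappa$-orbital integral of $f_{w_1}$, with $\kappa$ conjugate to the semisimple element of the datum. Since $f_{w_1}$ is special, only the data of Proposition \ref{data} remain.

Let $\varphi$ be obtained from $f^L$ by applying $\flat$ at $\Sigma$ and at the real places. We apply the same stabilization to the elliptic terms of the trace formula of $H_L$ for $\varphi$. The centralizer of a contributing element is elliptic at $w_1$, so a non-trivial global $\kappa$ stays non-trivial at $w_1$. The corresponding $\kappa$-orbital integral of $\varphi_{w_1}$ is zero, because its orbital integrals are constant on stable classes. Hence the sum of the elliptic terms is a fixed positive multiple of $ST(\varphi)=ST(f^L)$.

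The function $\varphi$ is cuspidal at two places. By \cite{Ar}, Theorem 7.1, the sum of the elliptic terms equals the discrete part $\sum_\sigma a(\sigma)\tr\sigma(\varphi)$ of the trace formula. This converges absolutely by \cite{Mu}. The difference $a(\sigma)-m(\sigma)$ comes from representations induced from a proper Levi subgroup, with inducing datum fixed by a non-trivial Weyl element. These have singular infinitesimal character at every real place.
\end{proof}

\section{The real places}

Let $v$ be real. All maximal tori of $G(F_v)$ are conjugate and connected, and we fix one, $T_v$. Stable conjugacy of regular elements is the same as conjugacy. Let $W_v\subset W$ be the Weyl group of $T_v$ in $G(F_v)$. For $v\neq v_0$ we have $W_v=W$.

At $v_0$ we have $T_{v_0}=T_M\times\R$, where $T_M$ is a maximal torus of $\Spin(6)$. We write its quasi-characters as
\begin{equation*}
e^\lambda(x,t)=e^{i\mu\cdot x+\nu t},\qquad\lambda=(\mu_1,\mu_2,\mu_3,\nu),
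\end{equation*}
with $\mu$ a weight of $\Spin(6)$ and $\nu\in\C$. The group $W_{v_0}$ is the stabilizer of $\{\pm e_4\}$.

Up to stable conjugacy at most one maximal torus of $H_L$ over $F_v$ comes from $G$. We identify it with $T_v$ in such a way that its roots are the $\pm\theta_i$. At $v_0$ we have $L_{v_0}=\R\times\R\times\C$. The roots $\theta_0,\theta_1$ are imaginary and belong to the real factors, and $\theta_2,\theta_3$ belong to the complex factor. The Weyl denominators
\begin{equation*}
\delta_G=\prod_{\alpha>0}(e^{\alpha/2}-e^{-\alpha/2}),\qquad\delta_H=\prod_{i=0}^3(e^{\theta_i/2}-e^{-\theta_i/2})
\end{equation*}
are well-defined real-valued functions on $T_v$.

\begin{lemma}\label{real}
For $f\in C_c^\infty(G(F_v))$ set $\phi_f(\gamma):=\sgn(\delta_G(\gamma))\,O_\gamma(f)$. There are non-zero constants $c,c'$ such that for all irreducible $\pi_v$ and $\sigma_v$
\begin{equation*}
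\tr\pi_v(f)=c\int_{T_v}\delta_G\Theta_{\pi_v}\,\phi_f,\qquad\Theta^\flat_{\sigma_v}(f^L)=c'\int_{T_v}\delta_H\Theta^\flat_{\sigma_v}\,\phi_f .
\end{equation*}
\end{lemma}
\begin{proof}
By the Weyl integration formula it suffices to show that $\Delta$ is a constant multiple of $\sgn(\delta_G/\delta_H)$ on $T_v$. Up to a constant, $\Delta$ is the transfer factor of the Levi subgroups in which $T_v$ is elliptic. Shelstad's formula for the latter, see \cite{Ko2}, \S7, is a constant times the phase of $\prod(1-e^{-\alpha})$ times a quasi-character of $T_v$. The product runs over the positive imaginary roots not in $H_L$. The differential of the quasi-character is the half sum of these roots plus a term given by $\xi_L|_{\C^\times}$. This term vanishes, since the Weil group acts through a finite quotient. As $T_v$ is connected, $\Delta$ is a constant times the phase of $\prod(e^{\alpha/2}-e^{-\alpha/2})$. The remaining roots $e_i\pm e_4$ at $v_0$ contribute factors $2\cos x_i-2\cosh t$ to $\delta_G/\delta_H$, and these have constant sign.
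\end{proof}

The functions $\delta_G\Theta_{\pi_v}$ and $\delta_H\Theta^\flat_{\sigma_v}$ on $T_v$ are finite linear combinations of quasi-characters $e^\lambda$, where each $\lambda$ represents the infinitesimal character.

\begin{definition}
For $N=\sum_\lambda N[\lambda]e^\lambda$ on $T_v$ we set $n_\lambda(N):=\sum_{w\in W_v}\sgn(w)N[w\lambda]$. We put
\begin{equation*}
\lambda_0=(2,1,0,3),\quad\lambda_1=(3,1,0,2),\quad\lambda_2=(3,2,0,1),\quad\lambda_3=(3,2,1,0).
\end{equation*}
For a representation $\sigma$ of $H_L(\A)$ and $0\leq j\leq3$ we define
\begin{equation*}
n_j(\sigma):=n_{\lambda_j}(\delta_H\Theta^\flat_{\sigma_{v_0}})\prod_{v|\infty,\ v\neq v_0}n_\rho(\delta_H\Theta^\flat_{\sigma_v}).
\end{equation*}
If at some real place no torus of $H_L$ comes from $G$, we set $n_j(\sigma):=0$.
\end{definition}

\begin{remark}\label{matsushima}
We recall from \cite{BW}, VI.4, that $\Spin(7,1)$ has four irreducible representations $J_0,\dots,J_3$ with infinitesimal character $\rho$. The $(\mathfrak g,K)$-cohomology of $J_k$ is one-dimensional in the degrees $k$ and $7-k$ and zero otherwise. Let $I_j$ be the principal series with
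\begin{equation*}
\delta_G\Theta_{I_j}=\pm\sum_{w\in W_{v_0}}\sgn(w)e^{w\lambda_j}.
\end{equation*}
In the Grothendieck group one has $I_j=J_j+J_{j+1}$ for $j\leq2$ and $I_3=J_3$. Thus $J_k=\sum_{j\geq k}(-1)^{j-k}I_j$. By strong approximation and Matsushima's formula, for $k\leq3$ the module $H^k(G)$ is the sum of the $m(\pi)\pi_f$ over all $\pi$ with $\pi_{v_0}=J_k$ and $\pi_v$ trivial at the other real places.
\end{remark}

\section{The trace identity}

\begin{proposition}\label{identity}
Let $h=\otimes h_v\in C_c^\infty(G(\A_f))$ be special at two places and let $\Sigma$ be a finite set of finite places containing them. For $0\leq j\leq3$ we have
\begin{equation*}
\sum_{k\leq j}(-1)^k\tr(h\,|\,H^k(G))=\sum_Lc_{L,j}\sum_\sigma m(\sigma)\,n_j(\sigma)\prod_{v\in\Sigma}\Theta^\flat_{\sigma_v}(h_v^L)\prod_{v\notin\Sigma}\tr\sigma_v(h_v^L).
\end{equation*}
The constants $c_{L,j}$ are non-zero and independent of $h$ and $\Sigma$, and the sums are finite.
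\end{proposition}
\begin{proof}
Write $\lambda_j=(\mu,3-j)$. Let $g\in C_c^\infty(\R)$ and $\hat g(\nu):=\int g(t)e^{\nu t}dt$. By the invariant Paley--Wiener theorem \cite{CD} there is a $K$-finite function $f_g$ on $G(F_{v_0})$ with
\begin{equation*}
\phi_{f_g}=\sum_{w\in W_{v_0}}\sgn(w)\,w\bigl(e^{-i\mu\cdot x}g(t)\bigr).
\end{equation*}
At the other real places we take $f_v=1$, so that $\phi_{f_v}$ is a non-zero multiple of $\delta_G$. We insert these functions and $h$ in Proposition \ref{compare} and use Lemma \ref{real}. A real place $v\neq v_0$ selects the trivial representation on the left, and gives a fixed non-zero multiple of $n_\rho(\delta_H\Theta^\flat_{\sigma_v})$ on the right. The place $v_0$ gives a fixed non-zero multiple of
\begin{equation}\label{exponents}
\sum_\nu n_{(\mu,\nu)}(N)\,\hat g(\nu),\qquad N=\delta_G\Theta_{\pi_{v_0}}\ \text{ or }\ N=\delta_H\Theta^\flat_{\sigma_{v_0}}.
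\end{equation}

For a given representation, all $\nu$ occurring in \eqref{exponents} have the same square $y$, because $|\mu|^2+\nu^2$ is determined by the Casimir eigenvalue. As the representations are unitary, $y$ is real and $|\operatorname{Re}\nu|\leq3$, so $y\in(-\infty,9]$. We fix $g\geq0$, $g\neq0$, and collect the terms of both sides according to $y$. The difference of the two sides becomes a finite discrete measure on $(-\infty,9]$.

If $\beta\in C_c^\infty(\R)$ is even, replacing $g$ by $g*\beta$ multiplies each term by $\hat\beta(\sqrt y)$. So our measure annihilates all functions $y\mapsto\hat\beta(\sqrt y)$. They form an algebra which is closed under conjugation, separates points and has no common zero. By the Stone--Weierstrass theorem it is dense in $C_0((-\infty,9])$. Hence the measure is zero, and the identity holds for the terms with $y=(3-j)^2$ alone.

These terms have infinitesimal character in $W\rho$ at $v_0$, which is regular, so $a(\sigma)=m(\sigma)$. For $j\leq2$ the weights $(\mu,\pm(3-j))$ are exchanged by an element of $W_{v_0}$ of sign $+1$. Thus for every $j$ the expression \eqref{exponents} is a fixed positive multiple of $n_{\lambda_j}(N)$. By Remark \ref{matsushima}, the number $n_{\lambda_j}(\delta_G\Theta_{J_k})$ is a fixed non-zero multiple of $(-1)^k$ for $k\leq j$, and it is zero for $k>j$. This gives the formula. The sums are finite because the level and the infinitesimal characters are bounded.
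\end{proof}

\chapter{Construction of cohomology classes}\label{ch4}

We now show that the right-hand side of Proposition \ref{identity} can be made non-zero. There are two possible sources of cancellation. Locally, an element of $G$ is related to as many as twelve stable classes in $H$. Globally, different $\sigma$ may give the same Hecke eigenvalues on $G$.

\section{Two families of automorphic representations}

Let $D_k$ be the discrete series of $PGL_2(\R)$ of even weight $k$.

\begin{definition}
Let $\Pi$ be an automorphic representation of $H_{ad}(\A)=PGL_2(\A)\times PGL_2(\A_E)$.
\begin{itemize}
\item $\Pi$ is of \emph{type $2$} if $\Pi=\tau\boxtimes1$, where $\tau$ is cuspidal and equal to $D_6$ at all real places.
\item $\Pi$ is of \emph{type $3$} if $\Pi=1\boxtimes\tau$, where $\tau$ is cuspidal and everywhere tempered, equal to $D_4$ at all real places of $E$, and equal to the base change of $D_4$ at the complex place.
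\end{itemize}
\end{definition}

In type $2$ the representation $\tau$ is everywhere tempered by \cite{Bl}. We regard the character $\Theta_{\Pi_v}$ as a stably invariant function on $H(F_v)$, and define $n_j(\Pi)$ as before.

\begin{lemma}\label{arch}
If $\Pi$ is of type $j$, then $n_j(\Pi)\neq0$ and $n_{j-1}(\Pi)=0$.
\end{lemma}
\begin{proof}
On the elliptic torus, the character of $D_k$ is minus the character of the representation of dimension $k-1$. In type $2$ we get at every real place
\begin{equation*}
\delta_H\Theta_{\Pi_v}=\pm\sum_{w\in W_H}\sgn(w)e^{w\lambda},\qquad\lambda=\tfrac12(5\theta_0+\theta_1+\theta_2+\theta_3)=(3,2,1,0).
\end{equation*}
In type $3$ the same formula holds for $v\neq v_0$ with
\begin{equation*}
\lambda=\tfrac12(\theta_0+3\theta_1+3\theta_2+3\theta_3)=(2,-1,3,0)\in W\rho .
\end{equation*}
At $v_0$ the complex place contributes the factor $e^{3e_3}+e^{-3e_3}$, so the formula holds with $W_H\cap W_{v_0}$ in place of $W_H$.

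Since $\lambda$ is regular, all non-zero terms in $n_{\lambda'}(\delta_H\Theta_{\Pi_v})$ have the same sign. So this number is non-zero exactly when one of the exponents lies in $W_v\lambda'$. For $v\neq v_0$ and $\lambda'=\rho$ this is the case. At $v_0$ in type $2$, the weight $\lambda_2$ is an exponent and all exponents have $|\nu|\leq1$. At $v_0$ in type $3$, we have $\lambda\in W_{v_0}\lambda_3$ and all exponents have $\nu=0$.
\end{proof}

Let $k$ be a non-archimedean local field of characteristic zero and $B$ the quaternion division algebra over $k$. By \cite{JL}, a discrete series representation $\tau$ of $PGL_2(k)$ corresponds to an irreducible representation of the compact group $B^\times/k^\times$. We call its dimension $d(\tau)$. On elliptic elements the two characters differ by a sign. Hence $|\Theta_\tau|\leq d(\tau)$ on the elliptic set, with equality near the identity.

\begin{definition}
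A representation $\tau$ of $PGL_2(k)$ is \emph{large} if it is a discrete series and $d(\tau)>3\,[k^\times:k^{\times2}]^{1/2}$. A representation $\Pi$ of type $2$ or $3$ is \emph{large at $v$} if all components of its cuspidal factor at places above $v$ are large.
\end{definition}

The open subgroups of $B^\times/k^\times$ have finite abelianization. So this group has only finitely many irreducible representations of each dimension, and all but finitely many discrete series are large.

\begin{lemma}\label{exist3}
For every finite set $S$ of finite places there is a representation of type $3$ which is large at all $v\in S$.
\end{lemma}
\begin{proof}
The algebra $E\otimes F_v$ has at most one quadratic factor. We can therefore choose a totally imaginary quadratic extension $F'/F$ such that no place of $E$ above $S$ splits in $E':=EF'$. Let $\psi_0$ be a unitary Hecke character of $F'$ with archimedean components $(z/|z|)^3$, whose restriction to $\A^\times$ is the quadratic character of $F'/F$. Let $c$ be the conjugation of $E'/E$. For a Hecke character $\eta$ of $E'$ of finite order we set
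\begin{equation*}
\psi:=(\psi_0\circ\Norm_{E'/F'})\cdot\eta/\eta^c .
\end{equation*}
Its automorphic induction $\tau$ to $GL_2(\A_E)$ is tempered, has trivial central character and has the required archimedean components. The components of $\eta$ above $S$ can be any given characters of finite order (\cite{AT}, Chapter X). At each such place they produce infinitely many different supercuspidal representations. So we may choose all of them large, and then $\tau$ is cuspidal.
\end{proof}

\section{Choice of the Hecke operators}

\begin{definition}
A function $h_v\in C_c^\infty(G(F_v))$ is \emph{adapted} if the stable orbital integrals of $h_v^H$ vanish outside the image of $H_{sc}(F_v)$.
\end{definition}

This image contains all squares, since the cokernel embeds into $H^1(F_v,\mu_2)$. In particular $e_{v,k}$ is adapted for $v\notin S_0$.

\begin{lemma}\label{testS}
Let $\Pi$ be of type $2$ or $3$ and large at $v$. There is a special and adapted function $h_v$ with $\Theta_{\Pi_v}(h_v^H)\neq0$.
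\end{lemma}
\begin{proof}
Let $\gamma'\in H(F_v)$ be strongly $G$-regular and the image of an element $(g_0,(g_u)_{u|v})$ of $SL_2(F_v)\times\prod_{u|v}SL_2(E_u)$ with elliptic components. An elliptic torus transfers to every inner form (\cite{Ko1}, \S10). So $\gamma'=\gamma_{\theta_0}$ for a regular elliptic $\gamma\in G(F_v)$ with centralizer $T$.

The other Galois stable pairs $\pm\theta$ in the frame of $\theta_0$ correspond to the places $u|v$ of degree one, and there are at most three of them. We write $\gamma_u$ for the corresponding classes $\gamma_\theta$. By Remark \ref{roots}, $\gamma_u$ arises from $\gamma'$ by permuting the components with an element of $V_4$ which exchanges $g_0$ and $g_u$. In particular $\gamma_u$ is elliptic, lies in the image of $H_{sc}(F_v)$, and has the same discriminant $D^H$ as $\gamma'$. We claim that $\gamma'$ can be chosen such that
\begin{equation}\label{dominate}
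|\Theta_{\Pi_v}(\gamma')|>\sum_u|\Theta_{\Pi_v}(\gamma_u)| .
\end{equation}

The image of the norm one group $B^1$ has index $[F_v^\times:F_v^{\times2}]$ in $B^\times/F_v^\times$. By Schur orthogonality and the Cauchy--Schwarz inequality, the mean value over $B^1$ of the absolute value of an irreducible character is at most the square root of this index. For a large representation $\tau_1$ of $PGL_2(F_v)$, the mean value of $|\Theta_{\tau_1}|/d(\tau_1)$ is thus less than $1/3$.

In type $2$ we take $g_0$ close to $1$, and each $g_u$ of degree one such that $|\Theta_{\tau_v}(g_u)|<d(\tau_v)/3$. This gives \eqref{dominate}. In type $3$ we take all $g_u$ close to $1$, and $g_0$ such that $\sum_u|\Theta_{\tau_u}(g_0)|/d(\tau_u)<1$, where the sum is over the places of degree one. Then the left-hand side of \eqref{dominate} is $d:=\prod_{u|v}d(\tau_u)$, and $|\Theta_{\Pi_v}(\gamma_u)|\leq d\cdot|\Theta_{\tau_u}(g_0)|/d(\tau_u)$. This gives \eqref{dominate} again. All conditions are open, so they are compatible with $G$-regularity.

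Let $U$ be a small compact open neighborhood of $\gamma$ in $T(F_v)$. Choose $h_v$ supported on the stable conjugates of elements of $U$, with
\begin{equation*}
O_{\gamma_2}(h_v)=\langle\inv(\gamma_1,\gamma_2),\kappa_{\theta_0}\rangle
\end{equation*}
for $\gamma_1\in U$ and $\gamma_2$ stably conjugate to $\gamma_1$. Its $\kappa$-orbital integrals vanish for $\kappa\neq\kappa_{\theta_0}$, so it is special. By \eqref{kappa}, the stable orbital integrals of $h_v^H$ are supported near $\gamma'$ and the $\gamma_u$, so it is adapted. By \eqref{kappa} and \eqref{weyl}, the number $\Theta_{\Pi_v}(h_v^H)$ is a positive multiple of
\begin{equation*}
\Delta(\gamma',\gamma)\Theta_{\Pi_v}(\gamma')+\sum_u\Delta(\gamma_u,\gamma)\Theta_{\Pi_v}(\gamma_u),
\end{equation*}
which is non-zero by \eqref{dominate}.
\end{proof}

\begin{lemma}\label{testqs}
Let $\Pi$ be of type $2$ or $3$ and let $v$ be a finite place at which $G$ is quasi-split. There is an adapted function $h_v$ with $\Theta_{\Pi_v}(h_v^H)\neq0$.
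\end{lemma}
\begin{proof}
Let $I=\{1,2,3\}$ in type $2$ and $I=\{0\}$ in type $3$, so that $I$ indexes the factors on which $\Pi$ is trivial. The character of a non-zero admissible representation does not vanish identically near $1$. We can therefore choose a strongly $G$-regular $\gamma'\in H(F_v)$ with $\Theta_{\Pi_v}(\gamma')\neq0$, which is a square in its centralizer and whose components in $I$ are split. As $G$ is quasi-split, $\gamma'=\gamma_{\theta_0}$ for some $\gamma\in G(F_v)$ with centralizer $T$. The cocharacter $y:=\sum_{i\in I}\theta_i^\vee$ of $T$ is defined over $F_v$.

We consider the elements $\gamma(a):=\gamma\,y(a^2)$ for $a\in F_v^\times$ and $|a|\to\infty$. They are regular for large $|a|$. The character of a tempered representation of $PGL_2$, multiplied by $|D|^{1/2}$, is bounded. Hence for $\theta=w\theta_0$ we have
\begin{equation*}
|D^H(\gamma(a)_\theta)|^{1/2}\,|\Theta_{\Pi_v}(\gamma(a)_\theta)|=O(|a|^{s(\theta)}),\qquad s(\theta):=\sum_{i\in I}|\langle w\theta_i,y\rangle| .
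\end{equation*}
For $\theta=\theta_0$ the left-hand side is of exact order $|a|^{2|I|}$, because the components outside $I$ do not depend on $a$.

Let $\theta\neq\pm\theta_0$. In type $3$ we have $s(\theta)=|\langle\theta,\theta_0^\vee\rangle|\leq1<2$. In type $2$ we have $y=e_1-e_2+2e_3$. The absolute values of $\langle\cdot,y\rangle$ are $0,2,2,2$ on the frame of $\theta_0$ and $3,1,1,1$ on each of the other two frames. Therefore $s(\theta)=6-|\langle\theta,y\rangle|<6$.

So for large $|a|$ the sum over $\pm\theta$ in \eqref{weyl} is non-zero at $\gamma(a)$. It is locally constant, and we let $h_v$ be the characteristic function of a small neighborhood of $\gamma(a)$. All elements of this neighborhood are squares in their centralizers. The related elements of $H(F_v)$ are then squares too, and so $h_v$ is adapted.
\end{proof}

\section{Separation of Hecke eigenvalues}

An irreducible representation $\sigma$ of $H_L(\A)$ has a Satake parameter $t(\sigma_v)$ for almost all $v$. The classes $\xi_L(t(\sigma_v))$ form a system of Hecke eigenvalues for $G$. We identify two systems if they agree at almost all places, and call the result $\mathfrak c(\sigma)$.

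Let $\Pi$ be of type $2$ or $3$. The pullbacks to $H(\A)$ of the automorphic forms in $\Pi$ lie in the discrete spectrum and are not all zero. We choose an irreducible constituent $\sigma^\Pi$ of this space. Its Satake parameters are the images of those of $\Pi$, and we set $\mathfrak c(\Pi):=\mathfrak c(\sigma^\Pi)$. In Lemma \ref{tilde} we take $\tilde\sigma^\Pi=\Pi$.

The map $H(F_v)\to PGL_2(F_v)$ is surjective, since its kernel comes from $\Res_{E/F}SL_2$. So in type $2$ the representation $\sigma^\Pi$ is just the pullback of $\tau$, and $c_v(\sigma^\Pi)=1$ for all $v$.

\begin{lemma}\label{separate}
Let $\sigma$ be a discrete automorphic representation of $H_L(\A)$ with $\mathfrak c(\sigma)=\mathfrak c(\Pi)$. Then $L=F\times E$ and $\sigma_v\cong\sigma_v^\Pi$ for almost all $v$. Moreover, one can take $\tilde\sigma=\Pi$ in Lemma \ref{tilde}.
\end{lemma}
\begin{proof}
For almost all $v$ the hyperbolic part of $t(\sigma_v)$ is conjugate in $\hat H_L$ to $q_v^x$, where $x=\sum_ix_i\theta_i$ with $x_i\geq0$. Here the $\theta_i$ are regarded as cocharacters of $\hat T$. Let $I(\sigma)\subset\{0,1,2,3\}$ index the factors on which $\tilde\sigma$ is trivial. We have $x_i=1/2$ for $i\in I(\sigma)$. For the other $i$ we have $x_i<1/4$ by \cite{GJ}. Therefore
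\begin{equation*}
\frac{|I(\sigma)|}4\leq\sum_ix_i^2<\frac{|I(\sigma)|+1}4,
\end{equation*}
with equality on the left only if $x_i=0$ for all $i\notin I(\sigma)$.

The number $\sum_ix_i^2$ depends only on $\xi_L(t(\sigma_v))$. For $\sigma^\Pi$ it is $3/4$ in type $2$ and $1/4$ in type $3$. It follows that $|I(\sigma)|=3$ or $1$, respectively, so $L$ is not a field. It also follows that $\sigma$ and $\sigma^\Pi$ have the same $x$, namely $\frac12(\theta_1+\theta_2+\theta_3)$ or $\frac12\theta_0$.

An element of $\hat G$ conjugating $\xi(t(\sigma_v))$ to $\xi(t(\sigma_v^\Pi))$ must then centralize $q_v^x$. This centralizer is the Levi subgroup whose roots are orthogonal to $x$. These are $\pm\theta_0^\vee$ in the first case and $\pm\theta_1^\vee,\pm\theta_2^\vee,\pm\theta_3^\vee$ in the second. So the centralizer lies in $\hat H$, and $\sigma_v\cong\sigma_v^\Pi$.

In particular the cuspidal factors of $\tilde\sigma$ and $\Pi$ have the same adjoint lift at almost all places. By \cite{Ra}, Theorem 4.1.2, they differ by a character twist. Such a twist does not change the restriction to $SL_2$.
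\end{proof}

We denote by $H^k(M_K)[\Pi]$ the subspace of $H^k(M_K,\C)$ on which almost all spherical Hecke algebras act through $\mathfrak c(\Pi)$.

\begin{proposition}\label{bound}
Let $\Pi$ be of type $j\in\{2,3\}$. Let $\Sigma\supset S_0$ be a finite set of finite places such that $\sigma_v^\Pi$ has a $K_v^H$-fixed vector for $v\notin\Sigma$. Let $h_\Sigma=\otimes_{v\in\Sigma}h_v$, where all $h_v$ are adapted and at least two are special. Let $h_\Sigma$ be bi-invariant under $K_\Sigma$, and put $K=K_\Sigma\prod_{v\notin\Sigma}K_v$. Then
\begin{equation*}
\dim H^j(M_K)[\Pi]\geq\frac C{\|h_\Sigma\|_1}\prod_{v\in\Sigma}c_v(\sigma^\Pi)\,|\Theta_{\Pi_v}(h_v^H)| ,
\end{equation*}
where $C>0$ is independent of $\Pi$, $\Sigma$ and $h_\Sigma$.
\end{proposition}
\begin{proof}
We apply Proposition \ref{identity} to $h=h_\Sigma\otimes h^\Sigma$ with $h^\Sigma$ spherical. By (T2) only the finitely many $L$ which are unramified outside $\Sigma$ occur. Let $\Sigma'\supset\Sigma$ be a finite set outside of which the first assertion of (T2) holds for all of them. We take $h_v$ to be the unit for $v\in\Sigma'\setminus\Sigma$, and let it vary for $v\notin\Sigma'$.

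Both sides of the identity are then finite linear combinations of characters of the Hecke algebra outside $\Sigma'$. By linear independence of characters, the identity remains true if we keep only the terms belonging to $\mathfrak c(\Pi)$. We evaluate these at the unit. By Lemma \ref{separate} only $L=F\times E$ survives, and $\Theta^\flat_{\sigma_v}=c_v(\sigma)\Theta_{\Pi_v}$ on the image of $H_{sc}(F_v)$ for every $v$. At a real place this image contains the connected torus $T_v$. At $v\in\Sigma$ the function $h_v$ is adapted. For $0\leq i\leq3$ we obtain
\begin{equation*}
\sum_{k\leq i}(-1)^k\tr\bigl(h_\Sigma\,|\,H^k(M_K)[\Pi]\bigr)=c_{F\times E,i}\;n_i(\Pi)\;P\prod_{v\in\Sigma}\Theta_{\Pi_v}(h_v^H),
\end{equation*}
where
\begin{equation*}
P:=\sum_{\mathfrak c(\sigma)=\mathfrak c(\Pi)}m(\sigma)\prod_{v\in\Sigma\text{ or }v|\infty}c_v(\sigma)\prod_{v\notin\Sigma\text{ finite}}\dim\sigma_v^{K_v^H}.
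\end{equation*}
All terms of $P$ are non-negative. The term of $\sigma^\Pi$ shows that $P\geq16^{-[F:\Q]}\prod_{v\in\Sigma}c_v(\sigma^\Pi)$.

We subtract the formula for $i=j-1$ from the formula for $i=j$. By Lemma \ref{arch} this gives
\begin{equation*}
\bigl|\tr\bigl(h_\Sigma\,|\,H^j(M_K)[\Pi]\bigr)\bigr|\geq C\prod_{v\in\Sigma}c_v(\sigma^\Pi)\,|\Theta_{\Pi_v}(h_v^H)| .
\end{equation*}
Since $H^j(G)$ is unitary, $h_\Sigma$ acts with operator norm at most $\|h_\Sigma\|_1$. The claim follows.
\end{proof}

\section{Determination of the Betti numbers}

We can now lift both families to the cohomology and count the resulting classes.

\begin{theorem}\label{lift}
Let $\Pi$ be of type $j\in\{2,3\}$. Suppose that $\Pi$ is large at two finite places, and at every finite place where $G$ is not quasi-split. Then the system $\mathfrak c(\Pi)$ occurs in $H^j(G)$.
\end{theorem}
\begin{proof}
Take $\Sigma$ as in Proposition \ref{bound}, containing the places named in the hypothesis. Choose $h_v$ by Lemma \ref{testS} at these places and by Lemma \ref{testqs} at the other places of $\Sigma$. The lower bound of Proposition \ref{bound} is then positive.
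\end{proof}

\begin{theorem}\label{main}
There are a finite set $S$ of finite places and a compact open subgroup $K_S$ such that for all ideals $\nf\neq\Oc_F$ prime to $S$
\begin{equation*}
b_2(M(\nf))\geq c\,\Norm(\nf)^{11},\qquad b_3(M(\nf))\geq c_\varepsilon\Norm(\nf)^{11-\varepsilon}.
\end{equation*}
\end{theorem}
\begin{proof}
By Lemma \ref{exist3} there is a representation $\Pi'$ of type $3$ which is large at $S_0$. Let $S\supset S_0$ be a finite set outside of which $\Pi'$ and $\sigma^{\Pi'}$ are unramified, and such that $|S|+[F:\Q]$ is even. Let $h'_S$ be given for $\Pi'$ by Lemma \ref{testS} at $S_0$ and by Lemma \ref{testqs} at $S\setminus S_0$.

For each $v\in S$ we also fix a large representation $\tau_v^0$ of $PGL_2(F_v)$. The construction in Lemma \ref{testS} is local, and we let $h_S$ be the function it gives for the $\tau_v^0\boxtimes1$. We choose $K_S$ so small that $h_S$ and $h'_S$ are bi-invariant under it and that all $M(\nf)$ are manifolds.

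Let $\nf=\prod\mathfrak p_v^{k_v}$ and $\Sigma=S\cup\{v\,|\,\nf\}$. At $v\,|\,\nf$ we take $h_v=e_{v,k_v}$, which has $L^1$-norm one. By (T3) we have $\prod_{v|\nf}|r_{v,k_v}|\gg\Norm(\nf)^8$. The residue characteristics are odd, so the principal congruence subgroups of $H(F_v)$ map onto those of $H_{ad}(F_v)$. Hence $\Theta_{\Pi_v}(e^H_{v,k})$ is the dimension of the space of vectors of principal level $k$ in $\Pi_v$.

\emph{Degree three.} For $v\,|\,\nf$ the cuspidal factor of $\Pi'_v$ is an irreducible unramified principal series of $PGL_2(E\otimes F_v)$. Its space of vectors of level $k$ has dimension $|\mathbb P^1(\Oc_E/\mathfrak p_v^k\Oc_E)|\geq q_v^{3k}$. Moreover $c_v(\sigma^{\Pi'})\geq4^{-4}$. Let $\omega(\nf)$ be the number of prime factors of $\nf$. Proposition \ref{bound} gives
\begin{equation*}
b_3(M(\nf))\gg4^{-4\omega(\nf)}\Norm(\nf)^{8+3}\gg_\varepsilon\Norm(\nf)^{11-\varepsilon}.
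\end{equation*}

\emph{Degree two.} Let $\mathcal F$ be the set of cuspidal representations $\tau$ of $PGL_2(\A)$ with $\tau_v=D_6$ at the real places and $\tau_v=\tau_v^0$ for $v\in S$. Let $d_\nf(\tau)$ be the dimension of the space of vectors of principal level $\nf$ in the product of the components of $\tau$ at the finite places outside $S$. If $d_\nf(\tau)>0$, Proposition \ref{bound} applies and gives
\begin{equation*}
\dim H^2(M(\nf))[\tau\boxtimes1]\gg\Norm(\nf)^8\,d_\nf(\tau),
\end{equation*}
uniformly in $\tau$ and $\nf$. By Lemma \ref{separate} and strong multiplicity one, different $\tau$ have different systems $\mathfrak c(\tau\boxtimes1)$. Therefore
\begin{equation*}
b_2(M(\nf))\gg\Norm(\nf)^8\sum_{\tau\in\mathcal F}d_\nf(\tau).
\end{equation*}

Let $B$ be the quaternion algebra over $F$ ramified exactly at $S$ and at the real places, and let $G'$ be the group $B^\times$ modulo its center. By \cite{JL}, the last sum is the dimension of a space of automorphic forms on $G'$ of principal level $\nf$. These forms take values in a fixed irreducible representation, of dimension greater than one, of the compact group $\prod_{v\in S\text{ or }v|\infty}G'(F_v)$. The stabilizers in $G'(F)$ of the relevant double cosets are finite. They lie in a torsion-free congruence subgroup at each place dividing $\nf$, so they are trivial. Hence the dimension is a fixed positive multiple of $|PGL_2(\Oc_F/\nf)|$, and this order is $\gg\Norm(\nf)^3$. We conclude that $b_2(M(\nf))\gg\Norm(\nf)^{11}$.
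\end{proof}

The volume of $M(\nf)$ is a constant multiple of $|G(\Oc_F/\nf)|$, which is of order $\Norm(\nf)^{28}$. The manifolds $M(\nf)$ are closed and orientable. So Theorem \ref{main} and Poincar\'e duality give the theorem of the introduction.

\begin{corollary}
Every arithmetic hyperbolic $7$-manifold of triality type has finite covers for which $b_2$, $b_3$, $b_4$ and $b_5$ are simultaneously as large as we please.
\end{corollary}
\begin{proof}
Such a manifold has a common finite cover with each $M(\nf)$, and Betti numbers do not decrease in finite covers.
\end{proof}

\end{document}
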